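\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\mmse}{\operatorname{mmse}}

\title{Inverse theorems for symmetrization inequalities\\ in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Successive symmetrizations show that, for a given volume, balls have the smallest perimeter and the smallest parallel sets. We describe the sets which miss these minima by an arbitrary factor, with bounds independent of the dimension. If $E\subset\R^d$ has the volume of a ball $B$ and $P(E)^d\le KP(B)^d$, then half of $E$ is covered by $(2K)^C$ translates of $B$, where $C$ is an absolute constant. The same holds if $|E\oplus B|\le K|2B|$. A power of $K$ is necessary. For any convex body $Q$ in place of $B$, a relative deficit $\delta$ in the Brunn--Minkowski inequality forces $|E\cap(Q+x)|^{1/d}\ge(1-C\delta^c)|Q|^{1/d}$ for some $x$, again with absolute constants.
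\end{abstract}

\section{Introduction}

Let $A$ be a convex body of $\R^d$ and $u$ a unit vector. Recentering on $u^\perp$ every chord of $A$ parallel to $u$ produces the \textit{Steiner symmetral} $S_uA$. Averaging $A$ with its mirror image produces the \textit{Minkowski symmetral} $B_uA$. Iterated along suitable directions, both operations turn $A$ into a ball. Coupier and Davydov \cite{CD} showed that they have the same universal sequences of directions and, building on Klartag \cite{K}, obtained almost sure rates for random directions.

These processes matter because of the quantities they improve. Steiner symmetrization keeps the volume and lowers the perimeter and the volume of parallel sets. Minkowski symmetrization keeps the mean width and raises the volume. The isoperimetric, Brunn--Minkowski and Urysohn inequalities follow.

This paper concerns the converse question: if the gain from rounding a set off is known, how much of the set was already round? Let $E$ have the volume of a ball $B$. A natural measure of the gain in perimeter is
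$$K=\big(P(E)/P(B)\big)^d ,$$
since a union of $m$ distant equal balls has $K=m$. One may ask whether $K$ always bounds the number of balls needed to describe $E$, whatever the dimension.

For small gains there is a well developed theory. Let $\alpha$ be the least fraction of $E$ lying outside a translate of $B$. Fusco, Maggi and Pratelli \cite{FuMP} proved that
\begin{equation}\label{classical}
\alpha^2\le C(d)\,(K^{1/d}-1).
\end{equation}
Figalli, Maggi and Pratelli \cite{FiMP} obtained a polynomial $C(d)$; see \cite{HL} for a recent proof of (\ref{classical}). Estimates of the same type hold for the Brunn--Minkowski inequality when one set is a ball \cite{FMM}, when one set is convex \cite{BJ}, and in general \cite{FHT}. Eldan and Klartag \cite{EK} gave Wasserstein estimates for convex bodies whose average has comparable volume.

However, no inequality of the form (\ref{classical}) says anything about $K\ge16$. Indeed, the example of two balls forces $C(d)(2^{1/d}-1)\ge1/4$, and then the right-hand side is at least $1$. For larger gains, simple averaging only finds a ball containing a fraction of the set which is exponentially small in $d$.

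Our first result (Theorem \ref{thm:ball}) removes this exponential loss for sums with a ball. If $|A\oplus B|\le K|2B|$, then $A$ is covered, up to a volume $\varepsilon|B|$, by $(2K/\varepsilon)^C$ translates of $B$. Conversely, a union of $K$ translates satisfies the hypothesis. The statement thus has the form of the polynomial Freiman--Ruzsa theorem \cite{GGMT}, with the forced doubling factor $2^d$ discounted.

Our second result (Theorem \ref{thm:per}) answers the question above. A fraction $1-\varepsilon$ of any set of finite perimeter is covered by $(2K)^{C/\varepsilon}$ balls of its own volume. This is optimal up to the value of $C$.

Our third result (Theorem \ref{thm:convex}) allows any convex body in place of the ball. Polynomial bounds then fail, but the Brunn--Minkowski inequality remains stable, uniformly in $d$, when sets are compared through $d$-th roots of volumes. As a consequence, if $B_u$ barely changes the volume radius of a convex body, then $S_u$ barely changes the body on this scale (Corollary \ref{cor:link}).

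To our knowledge the three theorems are new. They complement (\ref{classical}) and do not replace it: Theorems \ref{thm:ball} and \ref{thm:per} give no extra information as $K\to1$.

The proofs follow the entropy of a random point of the set along the heat flow. We use the F\"ollmer process in the manner of Lehec \cite{L} and of Eldan and Mikulincer \cite{EM}. Other debts are indicated where they occur.

Section \ref{sect:prelim} gathers notation and known facts. Sections \ref{sect:ball}, \ref{sect:per} and \ref{sect:convex} are devoted to the three theorems, and Section \ref{sect:open} to open questions. Two estimates on the ball are deferred to the Appendix.

\section{Volume radius and entropy}\label{sect:prelim}

Throughout, $d\ge2$, and $C,c$ are positive absolute constants which may change from line to line. We write $D$ for the closed unit ball, $|A|$ for volume, $\oplus$ for the Minkowski sum, $A_r=A\oplus rD$, and $\rho_A$ for the distance to $A$. The perimeter $P$ is that of De Giorgi; see \cite{Ma} for its basic properties.

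The \textit{volume radius} $r(A)$ is defined by $|r(A)D|=|A|$. The \textit{mean radius} $L(A)$ of a convex body is the average of its support function over the sphere. The Steiner and Minkowski processes have the limits $r(A)D$ and $L(A)D$, and Urysohn's inequality reads $r(A)\le L(A)$.

The letter $G$ denotes a standard Gaussian vector, independent of everything else. We write $h$ for differential entropy, $I$ for mutual information and $J$ for Fisher information. The relative entropy of $X$ with respect to $G$ is
$$H(X)=\tfrac12\E\|X\|^2+\tfrac d2\log2\pi-h(X).$$
We also set $\mmse(X|T)=\E\|X-\E[X|T]\|^2$. Besides the elementary rules of information theory \cite{CT}, we use the following facts.
\begin{itemize}
\item Gibbs' inequality: $h(Z)-\E\varphi(Z)\le\log\int e^{-\varphi}$, and its version relative to a probability measure.
\item The density $q$ of $Z=X+\sqrt sG$ satisfies $\nabla\log q(Z)=-s^{-1/2}\E[G|Z]$, and $\frac{d}{ds}h(Z)=\frac12J(Z)$.
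\item The logarithmic Sobolev inequality: $J(Z)\ge d-2(h(Z)-h(G))$.
\item The entropic form of Riesz's rearrangement inequality, due to Wang and Madiman \cite{WM}. If $X$ is uniform on $A$ and $X^*$ is uniform on $r(A)D$, then
\begin{equation}\label{WM}
h(X+\sqrt sG)\ge h(X^*+\sqrt sG).
\end{equation}
\end{itemize}

For a bounded random vector $X$ and $0\le t\le 1$, let
$$X^{(t)}=\sqrt t\,X+\sqrt{1-t}\,G,\qquad \eta_X(t)=h(X^{(t)})-h(G).$$
The function $\eta_X$ is described by the F\"ollmer process, for which we refer to \cite{L,EM}.

\begin{lem}\label{lem:F}
Let $X$ be uniform on a compact set of positive volume, and let $(W_t)$ be a Brownian motion with filtration $(\mathcal F_t)$. There is a continuous $L^2$ martingale $(v_t)_{0\le t<1}$, with $v_0=\E X$, such that $X_t=W_t+\int_0^tv_s\,ds$ has the following properties.
\begin{itemize}
\item[$(i)$] The process $(X_t)$ is Markov and generates $(\mathcal F_t)$. The pair $(X_1,X_t/\sqrt t)$ has the law of $(X,X^{(t)})$.
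\item[$(ii)$] With $m(t)=\E\|v_t\|^2$, we have $H(X^{(t)})=\frac12\int_0^tm(s)\,ds$ for $t\le 1$.
\end{itemize}
Moreover, every square integrable adapted process $w$ satisfies
\begin{equation}\label{drift}
H\Big(W_1+\int_0^1w_t\,dt\Big)\le\frac12\int_0^1\E\|w_t\|^2dt .
\end{equation}
\end{lem}

We identify $X$ with $X_1$. The function $m$ is nondecreasing and integrable, and $\E\|\int\varphi\,dv\|^2=\int\varphi^2dm$ for deterministic $\varphi$. By $(ii)$,
\begin{equation}\label{eta}
\eta_X(t)=\frac t2\big(\E\|X\|^2-d\big)-\frac12\int_0^tm(s)\,ds .
\end{equation}
In particular $\eta_X$ is concave and $\eta_X(0)=0$.

\section{Sums with a ball}\label{sect:ball}

\subsection{Inverse theorem}

\begin{thm}\label{thm:ball}
Let $B$ be a ball, $A\subset\R^d$ a compact set and $K\ge1$. Assume that $|A\oplus B|\le K|2B|$.
\begin{itemize}
\item[$(i)$] If $|A|\ge|B|/K$, there is $x$ such that $|A\cap(B+x)|\ge(2K)^{-C}|B|$.
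\item[$(ii)$] For every $\varepsilon\in(0,1)$, at most $(2K/\varepsilon)^C$ translates of $B$ cover $A$ up to a set of volume at most $\varepsilon|B|$.
\end{itemize}
\end{thm}

\begin{rem}
A union of $K$ distant balls of volume $|B|/K$ satisfies the hypotheses, and no translate of $B$ contains more than one of them. So a power of $K$ cannot be avoided.
\end{rem}

The theorem applies in particular to the gap between the limits of the two symmetrization processes.

\begin{cor}
Let $A$ be a convex body and $K=(L(A)/r(A))^d$. Then half of the volume of $A$ is covered by $(2K)^C$ translates of $r(A)D$.
\end{cor}

Indeed, Urysohn's inequality gives $r(A\oplus r(A)D)\le L(A)+r(A)\le2L(A)$.

The proof of Theorem \ref{thm:ball} rests on two propositions. The first one bounds the entropy along the heat flow by the volumes of parallel sets. It involves a Wills functional, whose relation to metric entropy is studied in \cite{Mo}.

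\begin{prop}\label{prop:wills}
Let $X$ be uniform on a compact set $A$ of positive volume. Let $a>1$ and $\lambda=a(a-1)$. Then
$$\log\int_{\R^d} e^{-\rho_A^2/2\lambda}\ \ge\ \frac d2\log(2\pi a^2)+\frac d{2a}+\int_0^1\frac{2(a-1)^2}{(a-t)^3}\,\eta_X(t)\,dt .$$
\end{prop}

The second one produces a center from two values of this entropy. It is akin to the results of Eldan, Lehec and Shenfeld \cite{ELS} and of Austin \cite{Au} on approximation by mixtures, but it yields a lower bound on mass rather than a transport estimate.

\begin{prop}\label{prop:center}
Every bounded random vector $X$ satisfies
$$\sup_{b\in\R^d}\E\exp\Big(\frac{d-\|X-b\|^2}4\Big)\ge\exp\big(4\eta_X(\tfrac12)-10\eta_X(\tfrac14)\big).$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:ball}]
Let $k=\log K$, and normalize so that $B=RD$ with $R=\sqrt d$. To prove $(i)$, we replace $A$ by a compact subset of volume exactly $e^{-k}|B|$. Let $X$ be uniform on $A$ and $\eta=\eta_X$.

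\textit{Step 1: parallel sets.} For $r\le R$, the Brunn--Minkowski inequality gives $r(A_r)+R-r\le r(A_R)\le2Re^{k/d}$. Hence $r(A_r)\le(R+r)(2e^{k/d}-1)\le (R+r)e^{2k/d}$, that is,
\begin{equation}\label{small}
|A_r|\le e^{2k}|B_r|\qquad(0\le r\le R),
\end{equation}
where $B_r=B\oplus rD$.

For $r\ge R$ we use Kneser's bound $|A_r|\le(r/R)^d|A_R|$. To see it, let $\pi(z)$ be a point of $A$ nearest to $z$. Since $\langle\pi(z)-\pi(z'),z-z'\rangle\ge0$, the map $z\mapsto\frac Rrz+(1-\frac Rr)\pi(z)$ multiplies distances by at least $R/r$, and it sends $A_r$ into $A_R$.

Take $a=3/2$, so that $\lambda=3/4$, and put
$$\mathcal W(A)=\int e^{-\rho_A^2/2\lambda}=\int_0^\infty|A_r|\,\frac r\lambda\, e^{-r^2/2\lambda}\,dr .$$
By (\ref{small}), the range $r\le R$ contributes at most $e^{2k}\mathcal W(B)$. Since $(r/R)^d\le e^{(r^2-R^2)/2}$, the range $r\ge R$ contributes at most
$$4|A_R|e^{-R^2/2\lambda}\le4e^k\mathcal W(B).$$
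Next, $\lambda+a=a^2$, so the Cauchy--Schwarz inequality gives
$$\|z\|^2\le(\rho_B(z)+R)^2\le a^2\big(\rho_B(z)^2/\lambda+d/a\big).$$
Therefore $\mathcal W(B)\le e^{d/2a}(2\pi a^2)^{d/2}$, and Proposition \ref{prop:wills} yields
\begin{equation}\label{upper}
\int_0^1\frac{\eta(t)}{2(3/2-t)^3}\,dt\le2k+\log5 .
\end{equation}

\textit{Step 2: entropy.} Let $Y$ be uniform on $B$, so that $X^*$ has the law of $e^{-k/d}Y$. By (\ref{WM}), and since Gaussian noise increases entropy,
$$h(X+\sqrt sG)\ge h\big(e^{-k/d}(Y+\sqrt sG)\big)=h(Y+\sqrt sG)-k .$$
Lemma \ref{lem:ballent} of the Appendix then gives
\begin{equation}\label{lower}
\eta(t)\ge-k+2\log(1-t).
\end{equation}
The weight in (\ref{upper}) lies between $4/27$ and $4$, and the right-hand side of (\ref{lower}) is integrable. So the positive part of $\eta$ has integral at most $C(k+1)$. As $\eta$ is concave and vanishes at $0$, we get $\eta(\frac14)\le C(k+1)$. Also $\eta(\frac12)\ge-k-2$. By Proposition \ref{prop:center}, there are $b\in\R^d$ and $0\le\ell\le C(k+1)$ such that
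\begin{equation}\label{weight}
\frac1{|B|}\int_Ae^{(d-\|x-b\|^2)/4}dx\ge e^{-\ell}.
\end{equation}

\textit{Step 3: a ball of the right radius.} Let $T=4(\ell+2)$. The points with $\|x-b\|^2>d+T$ contribute at most $e^{-T/4}$ to (\ref{weight}), because $|A|\le|B|$. The points with $\|x-b\|^2<d-T$ contribute at most $2e^{-T/4}$, because $\P(d-\|Y\|^2>s)\le e^{-s/2}$. Since $3e^{-T/4}\le\frac12e^{-\ell}$, we obtain
$$\big|A\cap(b+\sqrt{d+T}\,D)\big|\ge\tfrac12e^{-\ell-T/4}|B| .$$
If $T\le d$, Lemma \ref{lem:shrink} provides a translate of $B$ containing a fraction $e^{-CT}$ of this set. If $T>d$, we average $|A\cap(B+x)|$ over $x\in A\oplus B$ and find
$$\sup_x|A\cap(B+x)|\ge\frac{|A||B|}{|A\oplus B|}\ge e^{-2k}2^{-T}|B| .$$
In both cases $(i)$ follows, since $T\le C(k+1)$.

For $(ii)$, remove open translates of $B$ from $A$ one after another. As long as the remainder has volume greater than $\varepsilon|B|$, part $(i)$ applies to it with $K/\varepsilon$ in place of $K$, and we can remove a volume $(2K/\varepsilon)^{-C}|B|$. The argument for (\ref{small}) gives $|A|\le K^2|B|$, which bounds the number of steps.
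\end{proof}

\subsection{Proof of Proposition \ref{prop:wills}}

Both sides are invariant under translations, so assume $\E X=0$. With the notation of Lemma \ref{lem:F},
$$X=W_1+\xi,\qquad \xi=\int_0^1v_t\,dt=\int_0^1(1-t)\,dv_t .$$
We build a random vector $Z$ of large entropy which stays close to $X$. Let
$$\beta(t)=\frac{a(1-t)}{a-t},\qquad N_t=\int_0^t\beta\,dv,\qquad \zeta=\int_0^1N_t\,dt=\int_0^1(1-t)\beta\,dv,$$
and $Z=aW_1+\zeta$. Since $X\in A$, Gibbs' inequality gives
$$\log\int e^{-\rho_A^2/2\lambda}\ge h(Z)-\frac{\E\|Z-X\|^2}{2\lambda}.$$
By (\ref{drift}) applied to $Z/a$,
$$h(Z)\ge\frac d2\log(2\pi a^2)+\frac{\E\|Z\|^2}{2a^2}-\frac1{2a^2}\int_0^1(1-t)\beta^2\,dm .$$
We expand the two squares:
\begin{align*}
\frac{\E\|Z\|^2}{2a^2}&=\frac d2+\frac1a\E\langle W_1,\zeta\rangle+\frac1{2a^2}\int_0^1(1-t)^2\beta^2dm,\\
\frac{\E\|Z-X\|^2}{2\lambda}&=\frac{(a-1)d}{2a}+\frac1a\E\langle W_1,\zeta-\xi\rangle+\frac1{2\lambda}\int_0^1(1-t)^2(1-\beta)^2dm .
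\end{align*}
The terms $\E\langle W_1,\zeta\rangle$ cancel. Inserting the value of $\beta$ and writing $\varphi(t)=t(1-t)^2/(a-t)$, we arrive at
\begin{equation}\label{mid}
\log\int e^{-\rho_A^2/2\lambda}\ge\frac d2\log(2\pi a^2)+\frac d{2a}+\frac1a\Big(\E\langle W_1,\xi\rangle-\frac12\int_0^1\varphi\,dm\Big).
\end{equation}

It remains to express the bracket through $\eta=\eta_X$. We have $\E\|\xi\|^2=2\int_0^1(1-t)m\,dt$, so (\ref{eta}) gives
$$\E\langle W_1,\xi\rangle=\tfrac12\big(\E\|X\|^2-d-\E\|\xi\|^2\big)=2\int_0^1\eta\,dt .$$
Moreover $-\frac12dm=d\eta'$. We integrate by parts twice. There are no boundary terms, because $\varphi(0)=\eta(0)=0$, $\varphi$ has a double zero at $1$, and $(1-t)m(t)\to0$ as $t\to 1$. Hence the bracket in (\ref{mid}) equals $\int_0^1(2+\varphi'')\eta\,dt$. Finally,
$$2+\varphi''(t)=\frac{2a(a-1)^2}{(a-t)^3}. \eqno\square$$

\subsection{Proof of Proposition \ref{prop:center}}

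For a square integrable random vector $X$, consider the rate--distortion functional
$$\mathcal R(X)=\inf_T\big\{\mmse(X|T)+4I(X;T)\big\}-d ,$$
where $T$ runs over all random elements jointly distributed with $X$. Apply Gibbs' inequality, relative to the law of $X$, to the conditional law of $X$ given $T$, with $b=\E[X|T]$. Averaging over $T$ gives
\begin{equation}\label{gibbs}
\sup_b\E\,e^{(d-\|X-b\|^2)/4}\ge e^{-\mathcal R(X)/4}.
\end{equation}
To bound $\mathcal R$, we rotate the pair $(X,G)$, a device used by Carlen \cite{Ca}.

\begin{lem}\label{lem:rot}
Let $U=(X+G)/\sqrt2$. Then $\mathcal R(X)\le2\mathcal R(U)$. If $h(X)$ is finite, then also
$$\mathcal R(U)\le2\big(h(U)-h(G)\big)+4\big(2h(U)-h(X)-h(G)\big).$$
\end{lem}

\begin{proof}
The vector $V=(X-G)/\sqrt2$ has the same law as $U$. Fix any channel. Let $T_1$ and $T_2$ be its outputs on the inputs $U$ and $V$, drawn independently given $(U,V)$, and let $T=(T_1,T_2)$. Since $X$ and $G$ are independent,
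$$I(X;T)+I(G;T)\le I(U,V;T)\le I(U;T_1)+I(V;T_2)=2I(U;T_1).$$
Since $(X,G)\mapsto(U,V)$ is orthogonal,
$$\mmse(X|T)+\mmse(G|T)=\mmse(U|T)+\mmse(V|T)\le2\mmse(U|T_1).$$
Gibbs' inequality gives $h(G|T)\le\frac d2\log2\pi+\frac12\mmse(G|T)$, that is, $\mmse(G|T)+2I(G;T)\ge d$. Combining these three estimates,
$$\mmse(X|T)+4I(X;T)-d\le2\big(\mmse(U|T_1)+4I(U;T_1)-d\big).$$
This proves the first claim.

For the second, take $T=V$ in the definition of $\mathcal R(U)$. We have
$$I(U;V)=h(U)+h(V)-h(U,V)=2h(U)-h(X)-h(G).$$
Furthermore $U=V+\sqrt2G$ and $J(V)=2\E\|\E[G|V]\|^2$. Thus
$$\mmse(U|V)-d=2\mmse(G|V)-d=d-J(V),$$
which is at most $2(h(U)-h(G))$ by the logarithmic Sobolev inequality.
\end{proof}

The operation $X\mapsto U$ sends the law of $X^{(t)}$ to that of $X^{(t/2)}$. We use the first claim twice, and the second one with $X^{(1/2)}$ in place of $X$:
$$\mathcal R(X)\le4\mathcal R(X^{(1/4)})\le4\big(10\eta_X(\tfrac14)-4\eta_X(\tfrac12)\big).$$
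Together with (\ref{gibbs}), this proves the proposition. \qed

\section{Sets of small perimeter}\label{sect:per}

\begin{thm}\label{thm:per}
Let $E\subset\R^d$ be a measurable set having the same volume as a ball $B$, and assume that
$$P(E)^d\le K\,P(B)^d .$$
For every $\varepsilon\in(0,1)$, at most $(2K)^{C/\varepsilon}$ translates of $B$ cover $E$ up to a set of volume at most $\varepsilon|E|$. In particular,
$$\sup_x|E\cap(B+x)|\ge(2K)^{-C}|E| .$$
\end{thm}

\begin{rem}
The exponent $C/\varepsilon$ has the right order. Let $E$ consist of one ball and of $m$ small distant balls which together carry a fraction $2\varepsilon<1$ of the volume. As $d\to\infty$, the ratio $(P(E)/P(B))^d$ tends to a limit at most $2m^{2\varepsilon}$. Yet at least $m/2$ translates are needed.
\end{rem}

The perimeter of $E$ does not control its parallel sets. We therefore pass to a large subset whose mean curvature is bounded above in a variational sense. For $\kappa>0$, write $\mathcal J(F)=P(F)-\kappa|F|$, and let $\overline F$ be the support of Lebesgue measure restricted to $F$.

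\begin{prop}\label{prop:HK}
Let $F$ be a bounded set of finite perimeter and positive volume, such that $\mathcal J(F)\le\mathcal J(F')$ for all measurable $F'\subset F$. Let $R'=(d-1)/\kappa$. Then
$$|\overline F\oplus rD|\le(1+r/R')^d\,|\overline F|\qquad(r>0).$$
\end{prop}

This is a form of the Heintze--Karcher comparison \cite{HK}. We include a proof which needs no regularity theory. Its first step is the argument of Petridis \cite{Pe}, and its second step is a viscosity argument in the spirit of \cite{MS}.

\begin{proof}[Proof of Theorem \ref{thm:per}]
Let $B=RD$ and $k=\log(2K)$. By approximation, we may assume that $E$ is a bounded open set with smooth boundary and that $P(E)\le e^{k/d}P(B)$, provided we cover $E$ up to a volume $\frac34\varepsilon|E|$. Put
$$\ell=2k/\varepsilon,\qquad \kappa=\frac dR\,e^{\ell/d}.$$
By compactness and lower semicontinuity, $\mathcal J$ has a minimizer $F$ among the subsets of $E$. Let $\theta=|E\setminus F|/|E|$. The isoperimetric inequality gives $P(F)\ge\frac dR|F|$. So $\mathcal J(F)\le\mathcal J(E)$ implies $e^{\ell/d}\theta\le e^{k/d}-1+\theta$, whence
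$$\theta\le\frac{e^{k/d}-1}{e^{\ell/d}-1}\le\frac k\ell=\frac\varepsilon2 .$$

The set $\overline F$ lies in the closure of $E$, so $|\overline F|\le|E|$. Let $B'=R'D$. Then $R'\le R$ and
$$|E|=\Big(\frac d{d-1}\Big)^de^\ell|B'|\le4e^\ell|B'| .$$
Proposition \ref{prop:HK} now gives $|\overline F\oplus B'|\le4e^\ell|2B'|$. By Theorem \ref{thm:ball} $(ii)$, the set $\overline F$ is covered, up to a volume $\frac\varepsilon4|B'|\le\frac\varepsilon4|E|$, by
$$(32e^\ell/\varepsilon)^C\le(2K)^{C'/\varepsilon}$$
translates of $B'$, where $C'$ is absolute. This proves the first assertion. The second one follows by taking $\varepsilon=1/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:HK}]
Let $\rho=\rho_{\overline F}$, $\Omega_r=\{\rho<r\}$ and $p(r)=P(\Omega_r)$. By the coarea formula,
$$|\Omega_r|=|\overline F|+\int_0^rp(s)\,ds.$$

\textit{Step 1: $p(r)\le\kappa|\Omega_r|$.} Let $F_1$ be a translate of $F$, and let $S$ be a bounded set of finite perimeter. Submodularity of the perimeter and the hypothesis give
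$$\mathcal J(S\cup F_1)\le\mathcal J(S)+\mathcal J(F_1)-\mathcal J(S\cap F_1)\le\mathcal J(S).$$
Hence $\mathcal J\le0$ on finite unions of translates of $F$.

Let $(z_i)$ be dense in the open ball of radius $r$ about the origin, and let $S=\bigcup_i(F+z_i)$. Up to a null set, $S\subset\Omega_r$. Every $x\in\Omega_r$ is at distance less than $r$ from a density point $y$ of $F$. Letting $z_i\to x-y$, we get $|S\cap(x+sD)|\ge|F\cap(y+sD)|$ for all $s>0$. Thus $S=\Omega_r$ up to a null set, and the claim follows by lower semicontinuity.

\textit{Step 2: $\Delta\rho\le(d-1)/(R'+\rho)$ outside $\overline F$.} The function $\rho$ is locally semiconcave there, so the singular part of $\Delta\rho$ is nonpositive. By Alexandrov's theorem it suffices to consider a point $x\notin\overline F$ at which $\rho$ has a second order expansion.

Let $r=\rho(x)$, let $y\in\overline F$ be the nearest point, and let $\nu=(x-y)/r$. The second derivative of $\rho$ in the direction $\nu$ vanishes. So $\Delta\rho(x)=\sum\mu_i$, where $\mu_1,\dots,\mu_{d-1}$ are the eigenvalues of the Hessian restricted to $\nu^\perp$. We use the corresponding coordinates on $\nu^\perp$. Since $\rho\le\|\cdot-y\|$ with equality at $x$, we have $\mu_i\le1/r$. Fix $\tau>0$ and put
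$$\mu_i'=\mu_i-\tau,\qquad k_i=\frac{\mu_i'}{1-r\mu_i'}.$$

Let $z=y+w+s\nu$ be a point of $\overline F$ near $y$, with $w\perp\nu$. Define $w'\perp\nu$ by $w_i'=w_i/(1-r\mu_i')$. The inequality $\rho(x+w')^2\le\|x+w'-z\|^2$ reads
$$r^2+r\sum\mu_iw_i'^2+o(\|w'\|^2)\le(r-s)^2+r^2\sum\mu_i'^2w_i'^2 .$$
After rearranging,
$$g(z):=s-\frac{s^2}r+\frac12\sum k_iw_i^2\le-\frac{s^2}{2r}-\frac\tau2\|w'\|^2+o(\|w'\|^2).$$
Thus the polynomial $g$ vanishes at $y$ and is negative on $\overline F\setminus\{y\}$ near $y$. The field $\xi=\nabla g/\|\nabla g\|$ is smooth near $y$, and $\operatorname{div}\xi(y)=\sum k_i$.

Suppose that $\sum k_i>\kappa$. Choose a small ball $U$ about $y$ on which $\operatorname{div}\xi>\kappa$. For small $\epsilon>0$, the set $S=F\cap U\cap\{g>-\epsilon\}$ has positive volume and, up to a null set, stays away from $\partial U$. On $\{g=-\epsilon\}$ its outer normal is $-\xi$. For almost every such $\epsilon$, the divergence theorem gives
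$$\kappa|S|<\int_S\operatorname{div}\xi\le P(F)-P(F\setminus S).$$
This contradicts the hypothesis on $F$, so $\sum k_i\le\kappa$.

Now $\mu_i'=k_i/(1+rk_i)$, and $k\mapsto k/(1+rk)$ is concave and increasing on $k>-1/r$. Jensen's inequality yields $\sum\mu_i'\le(d-1)/(R'+r)$. We let $\tau\to0$.

\textit{Step 3.} Test the inequality of Step 2 against $\psi(\rho)$, where $\psi\ge0$ is smooth with compact support in $(0,\infty)$. By the coarea formula, $p'\le(d-1)p/(R'+r)$ in the sense of distributions. So $p(r)/(R'+r)^{d-1}$ agrees almost everywhere with a nonincreasing function. By Step 1, $\limsup_{r\to0}p(r)\le\kappa|\overline F|$. Therefore
$$p(r)\le\kappa|\overline F|\,(1+r/R')^{d-1}\quad\text{for almost every }r.$$
Integrating, and using $\kappa R'\le d$, we get $|\Omega_r|\le(1+r/R')^d|\overline F|$. Letting $r$ decrease to a given radius gives the same bound for the closed parallel set.
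\end{proof}

\section{Sums with a convex body}\label{sect:convex}

\begin{thm}\label{thm:convex}
Let $Q$ be a convex body of $\R^d$ and $A$ a compact set with $|A|=|Q|$. If $\delta>0$ and
$$|A\oplus Q|^{1/d}\le2(1+\delta)|Q|^{1/d},$$
then there is $x$ such that
$$|A\cap(Q+x)|^{1/d}\ge(1-C\delta^c)\,|Q|^{1/d}.$$
\end{thm}

\begin{rem}
For even $d$, take $Q=[0,1]^d$ and $A=[0,e^s]^{d/2}\times[0,e^{-s}]^{d/2}$. Then $1+\delta=\cosh(s/2)$, and the largest overlap is $e^{-ds/2}$. So $c\le1/2$. The choice $s=d^{-1/2}$ shows that Theorem \ref{thm:ball} fails with a cube in place of the ball.
\end{rem}

\begin{rem}
Dar \cite{Da} conjectured an inequality which would give the conclusion with $c=1/2$ for convex $A$. Xi and Leng \cite{XL} proved it in the plane. We do not reach this exponent.
\end{rem}

\begin{cor}\label{cor:link}
Let $A$ be a convex body with $r(B_uA)\le(1+\delta)r(A)$. Then there is $s\in\R$ such that $r\big((A-su)\cap S_uA\big)\ge(1-C\delta^c)\,r(A)$.
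\end{cor}

\begin{proof}
Let $\pi_u$ be the reflection in $u^\perp$, and apply Theorem \ref{thm:convex} with $Q=\pi_uA$. The function $x\mapsto|A\cap(\pi_uA+x)|$ is log-concave and invariant under $x\mapsto-\pi_ux$. So it is maximal at some point $2su$. The convex set $(A-su)\cap\pi_u(A-su)$ has this maximal volume. It is symmetric in $u^\perp$, hence contained in $S_u(A-su)=S_uA$.
\end{proof}

Let $N(A,Q)$ be the least number of translates of $Q$ which cover $A$, and put $B=\sqrt d\,D$. We need the existence of regular $M$-positions, due to Pisier \cite{Pi} for symmetric bodies and to Vritsiou \cite{Vr} in general.

\begin{lem}\label{lem:M}
There are absolute constants $C$ and $p\in(0,1/3]$ such that every convex body of $\R^d$ has an affine image $Q$ satisfying
$$\max\{N(Q,tB),\,N(B,tQ)\}\le\exp(Cd\,t^{-3p})\qquad(t\ge1).$$
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
We may assume that $\delta\le1/16$, and that $Q$ is as in Lemma \ref{lem:M}. Put $\sigma=\delta^{1/4}\le1/2$.

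\textit{Step 1: a coupling.} Let $X$ and $Y$ be uniform on $A$ and on $Q$. We construct them by Lemma \ref{lem:F} from the same Brownian motion, with drifts $v^X$ and $v^Y$, as in \cite{L,EM}. Let $w=v^X-v^Y$ and $\mu(t)=\E\|w_t\|^2$. Apply (\ref{drift}) to $Z=(X+Y)/2$. By the parallelogram identity,
$$H(Z)\le\tfrac12H(X)+\tfrac12H(Y)-\tfrac18\int_0^1\mu\,dt .$$
We also have $X-Y=\int_0^1w_t\,dt=w_0+\int_0^1(1-t)\,dw_t$. A second use of the parallelogram identity therefore gives
$$h(Z)-\log|Q|\ge\frac18\Big(\int_0^1\mu\,dt-\E\|X-Y\|^2\Big)=\frac18\int_0^1t(1-t)\,d\mu(t).$$
Since $Z$ takes values in $\frac12(A\oplus Q)$, we conclude that
\begin{equation}\label{coupling}
\int_0^1t(1-t)\,d\mu(t)\le8d\delta .
\end{equation}
Write $X=Y+b+\Xi$, where $\Xi=\int_\sigma^1(1-t)\,dw_t$. Then $b$ is $\mathcal F_\sigma$-measurable, and (\ref{coupling}) gives
\begin{equation}\label{error}
\E\|\Xi\|^2\le8d\delta/\sigma=8d\sigma^3 .
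\end{equation}

\textit{Step 2: $b$ carries little information on $X$.} Let
$$i_X(t)=I(X;X^{(t)})=\eta_X(t)-\tfrac d2\log(1-t),$$
a nondecreasing function of $t$. If the support of $X$ is covered by $n$ translates of $sB$, then conditioning on the index of a translate containing $X$ gives
\begin{equation}\label{cover}
i_X(t)\le\log n+\frac d2\log\Big(1+\frac{ts^2}{1-t}\Big).
\end{equation}
For $Y$, the choice $s=t^{-1/3}$ yields $i_Y(t)\le Cd\,t^p$ for $t\le1/2$. For $X$, a maximal packing argument shows that
$$N(A,2B)\le\frac{|A\oplus B|}{|B|}\le N(B,Q)\,N(Q,B)\,\frac{|A\oplus Q|}{|Q|}\le e^{Cd}.$$
So (\ref{cover}) gives $\eta_X(\frac12)\le Cd$.

Now put $\Lambda_X(t)=\eta_X(t)-t\eta_X'(t)$. By (\ref{eta}),
$$\Lambda_X(t)=\frac12\int_0^ts\,dm_X(s),\qquad m_X(s)=\E\|v^X_s\|^2.$$
Since $\eta_Y\le i_Y$ and $\eta_Y'\ge-d/(2(1-t))$, we have $\Lambda_Y(t)\le Cd\,t^p$ for $t\le1/2$. The martingale increments satisfy $dm_X\le2\,dm_Y+2\,d\mu$. With (\ref{coupling}), this gives
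$$\Lambda_X(t)\le Cd\,(t^p+\delta)\qquad(t\le1/2).$$
As $(\eta_X/t)'=-\Lambda_X/t^2$, it follows that
$$\eta_X(\sigma)=2\sigma\,\eta_X(\tfrac12)+\sigma\int_\sigma^{1/2}\frac{\Lambda_X(t)}{t^2}\,dt\le Cd\,\sigma^p .$$
By Lemma \ref{lem:F} $(i)$, we obtain
\begin{equation}\label{info}
I(X;b)\le i_X(\sigma)\le Cd\,\sigma^p .
\end{equation}

\textit{Step 3: absorbing the error.} Cover $\sigma B$ by translates of $\sigma^{2/3}Q$. By Lemma \ref{lem:M} and the convexity of $Q$,
$$|Q\oplus\sigma B|\le e^{Cd\sigma^p}(1+\sigma^{2/3})^d|Q|\le e^{C'd\sigma^p}|Q| .$$
Let $\gamma_s$ be the density of $sG$, and define
$$f=1_Q*\gamma_\sigma,\qquad\theta=\frac{|Q|}{16|Q\oplus\sigma B|},\qquad S=\{y\in Q: f(y)<\theta\}.$$
At least half of the mass of $1_S*\gamma_{\sigma/\sqrt2}$ lies in $Q\oplus\sigma B$. Hence, by the Cauchy--Schwarz inequality,
$$\theta|S|\ge\int_S1_S*\gamma_\sigma=\int(1_S*\gamma_{\sigma/\sqrt2})^2\ge\frac{|S|^2}{4|Q\oplus\sigma B|}.$$
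So $|S|\le|Q|/4$. With (\ref{error}) and Markov's inequality, we see that $f(Y)\ge\theta$ and $\|\Xi\|^2\le32d\sigma^3$ hold together with probability at least $1/2$.

The Cauchy--Schwarz inequality also gives $f(y+z)\ge f(y)^2e^{-\|z\|^2/\sigma^2}$ for all $y,z$. Therefore
$$\P\big(f(X-b)\ge\theta'\big)\ge\tfrac12,\qquad\text{where }\ \theta'=\theta^2e^{-32d\sigma}.$$
Let $X'$ be a copy of $X$ independent of $b$, and let $q=\P(f(X'-b)\ge\theta')$. The data processing inequality for relative entropy gives $I(X;b)\ge\frac12\log(1/q)-\log2$. By (\ref{info}),
$$\P(X'-b+\sigma G\in Q)\ge\theta'q\ge2^{-10}e^{-Cd\sigma^p}.$$
Fixing suitable values of $b$ and $G$, we find
\begin{equation}\label{almost}
\sup_x|A\cap(Q+x)|\ge2^{-10}e^{-Cd\delta^{p/4}}|Q| .
\end{equation}

\textit{Step 4: tensor powers.} The Cartesian powers $A^n$ and $Q^n$ in $\R^{nd}$ satisfy the hypothesis with the same $\delta$. Their largest overlap is the $n$-th power of that of $A$ and $Q$. Apply (\ref{almost}) to them and let $n\to\infty$. The factor $2^{-10}$ disappears, and the theorem follows with $c=p/4$.
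\end{proof}

\section{Open questions}\label{sect:open}

The constants in Theorems \ref{thm:ball} and \ref{thm:per} have not been optimized. Does every set with $P(E)^d\le KP(B)^d$ have a fraction $c/K$ of its volume in a translate of $B$? Unions of distant balls show that this would be the best possible.

Does Theorem \ref{thm:convex} hold with $c=1/2$? Estimate (\ref{coupling}) does not use the convexity of $Q$. Is the theorem true for two arbitrary compact sets?

Steiner symmetrization also proves the Faber--Krahn inequality and Riesz's rearrangement inequality. It would be interesting to have inverse theorems with polynomial, dimension-free bounds for these, and for the isoperimetric inequality on the sphere.

\appendix
\section{Appendix: two estimates on the ball}

In this appendix $B=\sqrt d\,D$.

\begin{lem}\label{lem:ballent}
If $Y$ is uniform on $B$, then $\eta_Y(t)\ge2\log(1-t)$ for $0\le t<1$.
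\end{lem}

\begin{proof}
Let $Z=Y+\sqrt sG$. By symmetry, $\E[G|Z]$ is parallel to $Z$. So
$$sJ(Z)=\E\|\E[G|Z]\|^2\le\E\frac{\langle G,Z\rangle^2}{\|Z\|^2}=d-\E\frac{\|Y\|^2\|G_\perp\|^2}{\|Z\|^2},$$
where $G_\perp$ is the component of $G$ orthogonal to $Y$. The last equality holds because the pairs $(G,Z)$ and $(G,Y)$ span parallelograms of equal area.

The variables $\|Y\|$ and $\|G_\perp\|$ are independent, and each has squared mean at least $d-2$. Also $\E\|Z\|^2\le d(1+s)$. By the Cauchy--Schwarz inequality, the last expectation above is at least $(d-4)/(1+s)$. Hence
$$J(Z)\le\frac d{1+s}+\frac4{s(1+s)}.$$
Thus $g(s)=h(Z)-\frac d2\log(2\pi e(1+s))$ satisfies $g'(s)\le2/(s(1+s))$. Since $h(Z)\ge h(\sqrt sG)$, we have $\liminf_{s\to\infty}g(s)\ge0$. Integrating from $s$ to infinity gives $g(s)\ge2\log\frac s{1+s}$. Finally $\eta_Y(t)=g(s)$ for $t=1/(1+s)$.
\end{proof}

\begin{lem}\label{lem:shrink}
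Let $8\le T\le d$. For every measurable $S\subset\sqrt{d+T}\,D$, there is $y$ such that $|S\cap(B+y)|\ge e^{-CT}|S|$.
\end{lem}

\begin{proof}
Let $y=\sqrt T\,\omega$, with $\omega$ uniform on the unit sphere, and let $t_0=\sqrt{T/(d+T)}$. Take $x\in S$ and suppose that $\langle x,\omega\rangle\ge t_0\|x\|$. Then
$$\|x-y\|^2\le\|x\|^2+T-2t_0\sqrt T\,\|x\|\le d,$$
since the middle expression is convex in $\|x\|$ and is at most $d$ at $\|x\|=0$ and at $\|x\|=\sqrt{d+T}$.

A coordinate of $\omega$ has density at least $c\sqrt d\,(1-t^2)^{d/2}$ on $[-1,1]$. On the interval $[t_0,t_0+1/(10\sqrt d)]$ we have $t\le3/4$ and $t^2\le3T/d$, so this density is at least $c\sqrt d\,e^{-3T}$. Each $x\in S$ therefore belongs to $B+y$ with probability at least $ce^{-3T}$. We conclude by Fubini's theorem.
\end{proof}

\end{document}
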